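\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\Mah}{Mah}

\title[Zeros of polynomials of random braids]{Almost sure convergence of the zeros of Alexander and Jones polynomials of random braids}
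\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $w_n$ be a random walk on the braid group $B_N$, $N \ge 3$, whose steps generate the group and have a finite first moment. We show that the zero measure of the Alexander polynomial of the closure of $w_n$ converges weakly almost surely. The limit is the normalized Laplacian of the sum of the positive Lyapunov exponents of the Burau representation. For positive $3$-braids, this proves the equidistribution conjecture of Dunfield and Tiozzo. We obtain the corresponding theorem for the Jones polynomial and for all of the $\mathfrak{sl}_M$ link polynomials.

\medskip

The main step is a small ball estimate for random matrix products, valid at almost every value of the parameter. It prevents cancellation between terms with the same exponential growth rate. The argument applies to sums of matrix coefficients of a large class of representations over $\Z[t, t^{-1}]$.
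\end{abstract}

\maketitle

\section{Introduction}

Let $B_N$ be the braid group on $N$ strands, with standard generators $\sigma_1, \dots, \sigma_{N-1}$ and word length $|\cdot|$. Let $g_1, g_2, \dots$ be i.i.d.\ elements of $B_N$ with law $\mu$, and set
\begin{equation}
\label{E:walk}
w_n = g_1 g_2 \cdots g_n.
\end{equation}
Our standing assumptions are that $\E |g_1| < \infty$ and that the support of $\mu$ generates the whole group (as a group, not necessarily as a semigroup). Closing up $w_n$ gives a random link, whose Alexander polynomial we denote by $\Delta_{w_n}$.

\medskip

A nonzero Laurent polynomial $F$ has $\br(F)$ zeros $z_1, \dots, z_{\br(F)}$ in $\C^* = \C \setminus \{0\}$, where the \textbf{breadth} $\br(F)$ is the difference between its largest and smallest exponents. Its \textbf{zero measure} is
$$
\nu_F = \frac{1}{\br(F)} \sum_{i=1}^{\br(F)} \delta_{z_i}.
$$
This paper concerns the almost sure behaviour of $\nu_F$ as $n \to \infty$, when $F$ is $\Delta_{w_n}$ or another polynomial invariant of the same link.

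\medskip

Motivated by observations of Dehornoy \cite{Deh}, Dunfield and Tiozzo \cite{DT} studied this problem for random positive $3$-braids, the basic case being $\mu$ uniform on $\{\sigma_1, \sigma_2\}$. They showed that asymptotically at least $69\%$ of the zeros lie on the unit circle, and found a zero-free region near the origin. Letting $\lambda(t)$ be the top Lyapunov exponent of the reduced Burau representation $\beta$ at $t$, they also introduced the \emph{bifurcation measure}
\begin{equation}
\label{E:bif}
\nu_{\mathrm{bif}} = \frac{1}{2\pi} \nabla^2 \max \{\lambda(t), \log |t|, 0\}.
\end{equation}
They conjectured that $\nu_{\mathrm{bif}}$ is the limit of the zero measures of $\Delta_{w_n}$, and proved this on a region of positive limiting mass. To our knowledge, the conjecture has remained open.

\medskip

The model for this conjecture is a theorem of Deroin and Dujardin \cite{DD}. For a holomorphic family of non-elementary representations into $\mathrm{PSL}_2(\C)$, they proved that the parameters where the squared trace of a random word takes a given value equidistribute towards the Laplacian of the Lyapunov exponent. In their setting the exponent is positive, so the trace overwhelms the given value.

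\medskip

For braids, no one term has to dominate. Up to a fixed factor and a monomial, $\Delta_{w_n}$ equals $\det(I - \beta(w_n))$. Aoun and Sert \cite{AS} showed under a second moment condition that the eigenvalues of a random matrix product grow at the rates given by the Lyapunov exponents. This determines the size of the determinant at parameters where no exponent is zero. At the remaining parameters an eigenvalue could be exponentially close to $1$, and there is no obvious reason for these parameters to form a negligible set. The Jones polynomial poses the same problem, since it is a sum of several traces whose growth rates may agree.

\medskip

Dauvergne \cite{Dau} overcame a similar difficulty for random sums $\sum \xi_i p_i$ of orthogonal polynomials with possibly discrete coefficients. He used Cartan's estimate to show that at almost every point, the values of the polynomials $p_i$ of \emph{low} degree are well separated. A small ball inequality then prevents the whole sum from being exponentially small, with a summable error probability. We carry this idea over to random matrix products. The low degree polynomials come from a short block of the walk, and the small ball inequality comes from non-amenability.

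\subsection{Main Results}

For $t \in \C^*$, let $\lambda_1(t) \ge \dots \ge \lambda_{N-1}(t)$ be the Lyapunov exponents of the walk \eqref{E:walk} in the reduced Burau representation at $t$. We write $\Mah(F) = \exp( \frac{1}{2\pi}\int_0^{2\pi} \log |F(e^{i\theta})| d\theta)$ for the Mahler measure.

\begin{theorem}[Alexander polynomial]
\label{T:alex}
Let $N \ge 3$, and define
$$
\chi(t) = \sum_{j=1}^{N-1} \max \{\lambda_j(t), 0\}.
$$
Then $\chi$ is subharmonic on $\C^*$, and $\nu = \frac{1}{2\pi}\nabla^2 \chi$ is a finite nonzero measure. Almost surely, $\Delta_{w_n} \ne 0$ for all large $n$, the zero measure of $\Delta_{w_n}$ converges weakly to $\nu/\nu(\C^*)$, and
$$
\frac{1}{n} \br(\Delta_{w_n}) \to \nu(\C^*), \qquad \frac{1}{n} \log \Mah(\Delta_{w_n}) \to \frac{1}{2\pi} \int_0^{2\pi} \chi(e^{i\theta}) d\theta.
$$
\end{theorem}

Suppose that $N = 3$ and $\mu$ is uniform on $\{\sigma_1, \sigma_2\}$. Then $\lambda_1 + \lambda_2 = \log|t|$, so $\chi$ is the function in \eqref{E:bif}. Also, $\br(\Delta_{w_n}) = n - 2$ once both generators have appeared, so $\nu(\C^*) = 1$. Theorem \ref{T:alex} therefore proves the conjecture of Dunfield and Tiozzo. Their paper contains further conjectures about the shape of the limit, such as the sharpness of the $69\%$ bound, and we do not address these.

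\medskip

For $M \ge 2$, let $P^M_w$ be the $\mathfrak{sl}_M$ specialization of the HOMFLYPT polynomial of the closure of $w$, multiplied by a power of $t^{1/2}$ so that it lies in $\Z[t, t^{-1}]$. The case $M = 2$ is the Jones polynomial. For a partition $Y$ of $N$, let $\lambda_Y(t)$ be the top Lyapunov exponent of the walk in the Hecke algebra representation $\pi_Y$ (see Section \ref{SS:hecke}).

\begin{theorem}[Jones and $\mathfrak{sl}_M$ polynomials]
\label{T:jones}
Let $N \ge 3$ and $M \ge 2$. All conclusions of Theorem \ref{T:alex} hold with $P^M_{w_n}$ in place of $\Delta_{w_n}$ and with
$$
\chi(t) = \max \{ \lambda_Y(t) : Y \text{ is a partition of $N$ with at most $M$ rows} \}.
$$
\end{theorem}

Both theorems come from a result that does not involve braids. Let $\Gamma$ be any finitely generated group, and let $w_n$ be a random walk on $\Gamma$ satisfying the standing assumptions. Consider representations
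$$
\rho_i : \Gamma \to \GL_{d_i}(\Z[t, t^{-1}]), \qquad i = 1, \dots, r,
$$
and let $\rho$ be their direct sum. Let $\Kb$ be an algebraic closure of $K = \Q(t)$, let $G$ be the Zariski closure of $\rho(\Gamma)$ over $\Kb$, and let $S$ be the commutator subgroup of the identity component $G^0$.

\begin{definition}
\label{D:adm}
The family $\{\rho_i\}$ is \textbf{admissible} if those $\rho_i$ with $d_i \ge 2$ are irreducible and pairwise non-isomorphic as representations of $S$ over $\Kb$.
\end{definition}

\begin{theorem}
\label{T:general}
Let $\{\rho_i\}$ be admissible. For each $i$, let $C_i$ be a nonzero $d_i \times d_i$ matrix over $\Z[t, t^{-1}]$, and let $\Lambda_i(t)$ be the top Lyapunov exponent of the walk in $\rho_i$ at $t$. Set
$$
F_w = \sum_{i=1}^r \tr (C_i \rho_i(w)), \qquad \chi = \max_{i} \Lambda_i.
$$
Assume that
\begin{equation}
\label{E:ties}
\begin{gathered}
\text{for almost every $t$, the maximum $\chi(t)$ is attained}\\
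\text{either by some $i$ with $d_i \ge 2$, or by exactly one $i$.}
\end{gathered}
\end{equation}
Then $\nu = \frac{1}{2\pi}\nabla^2 \chi$ is a finite measure on $\C^*$. Almost surely, $F_{w_n} \ne 0$ for all large $n$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\frac{1}{n} \log |F_{w_n}| \to \chi$ almost everywhere and in $L^1_{\mathrm{loc}}(\C^*)$.
\item $\frac{1}{n} \sum_{z} \delta_z \to \nu$ weakly on $\C^*$, where $z$ runs over the zeros of $F_{w_n}$ in $\C^*$ with multiplicity.
\item $\frac{1}{n} \log \Mah(F_{w_n}) \to \frac{1}{2\pi} \int_0^{2\pi} \chi(e^{i\theta}) d\theta$.
\end{enumerate}
\end{theorem}

Condition \eqref{E:ties} only concerns ties between two one-dimensional representations. All other ties are allowed, even on open sets of parameters.

\subsection{Examples}

In the next two examples, $\tau : \Gamma \to \SL_d(\Z[t, t^{-1}])$ has Zariski dense image and $d \ge 2$.

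\begin{example}[Matrix coefficients]
The family consisting of $\tau$ and the trivial representation is admissible, and \eqref{E:ties} is automatic. Hence the parameters where the trace of $\tau(w_n)$, or any fixed entry, equals a given integer equidistribute towards the Laplacian of the top Lyapunov exponent.
\end{example}

\begin{example}[Fixed vectors]
We have $\det(I - \tau(w)) = \sum_{j=0}^d (-1)^j \tr \wedge^j \tau(w)$, and the exterior powers form an admissible family. Condition \eqref{E:ties} holds because the top exponent of $\tau$ is nonnegative. Hence the parameters where $\tau(w_n)$ has a nonzero fixed vector equidistribute towards the Laplacian of the sum of the positive exponents.
\end{example}

\subsection{Remarks about the hypotheses}

(i) Theorem \ref{T:alex} fails for $N = 2$. Simple random walk on $B_2 = \Z$ visits the identity infinitely often, and at these times $\Delta_{w_n} = 0$. This also shows that \eqref{E:ties} cannot be dropped.

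\smallskip

(ii) In Definition \ref{D:adm}, it is not enough for the representations to be non-isomorphic on $\Gamma$. Let $e : B_N \to \Z$ be the exponent sum. For a symmetric walk, $(t^{e(w_n)} - 1) \tr \beta(w_n)$ vanishes identically for infinitely many $n$.

\smallskip

(iii) Our proof uses that the matrix entries have integer coefficients. It does not cover arbitrary holomorphic families.

\subsection*{Organization of the paper and a brief discussion of the proofs}

Section \ref{S:prelim} collects the results that we quote. In Section \ref{S:det}, we reduce Theorem \ref{T:general} to the convergence of $\frac1n \log |F_{w_n}(t)|$ at almost every $t$. The content of this convergence is the lower bound.

\medskip

To get the lower bound, we condition on all but a block of about $\log^2 n$ consecutive steps. Then $F_{w_n}(t)$ is a linear functional of the block, and we need a small ball estimate that is uniform in the functional. This is proved in Section \ref{S:small}. As in \cite{Dau}, Cartan's estimate and the Borel--Cantelli lemma show that at almost every $t$, the polynomials of low degree that arise are not too small. It follows that all blocks on which the functional is tiny satisfy one \emph{exact} linear relation over $\Q(t)$. Passing from approximate to exact relations by a Diophantine property is familiar from work on compact groups, see \cite{KR, BG}.

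\medskip

An exact relation holds with exponentially small probability. This is a version of known estimates on escape from subvarieties, due to Aoun \cite{Aoun} and Breuillard \cite{Bre}. We need a uniform statement that allows a centre, so we prove it in the appendix along the lines of Breuillard's argument. The main theorems are proved in Section \ref{S:conv}.

\subsection*{Notation}

We write $\rho_{i,t}$ and $\rho_t$ for the complex representations obtained by evaluating at $t \in \C^*$, and $\|\cdot\|$ for the operator norm. Let $J = \{i : d_i \ge 2\}$, and define the $K$-algebra $W$ and its ideal $W_0$ by
$$
W = \bigoplus_{i=1}^r \mathrm{Mat}_{d_i}(K), \qquad W_0 = \bigoplus_{i \in J} \mathrm{Mat}_{d_i}(K).
$$
Thus $\rho(w) \in W$. We write $W_\C$ for the same direct sum over $\C$. For $\ell \ge 1$, let $\cQ_\ell$ be the set of nonzero $Q \in \Z[t, t^{-1}]$ whose exponents lie in $[-\ell, \ell]$ and whose coefficients have absolute values summing to at most $e^\ell$. The phrase ``almost every $t$'' refers to planar Lebesgue measure.

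\section{Preliminaries}
\label{S:prelim}

\subsection{Potential Theory}

We use two classical facts.

\begin{lemma}[{\cite[Theorem 4.1.9]{Hor}}]
\label{L:compact}
Let $u_n$ be subharmonic functions on a connected open set which are uniformly bounded above on compact subsets. Either $u_n \to -\infty$ locally uniformly, or a subsequence converges in $L^1_{\mathrm{loc}}$.
\end{lemma}

\begin{lemma}[Cartan's estimate, {\cite[Lecture 11]{Lev}}]
\label{L:cartan}
There is an absolute constant $c_0$ such that for every monic polynomial $p$ of degree $D \ge 1$ and every $h > 0$, the set $\{|p| \le h^D\}$ has area at most $c_0 h^2$.
\end{lemma}

\subsection{Random matrix products}
\label{SS:products}

Since $\Gamma$ is finitely generated, there are a constant $A$ and a continuous function $t \mapsto a_t \ge 0$ on $\C^*$ such that, whenever $\ell \ge 1$ and $|w| \le \ell$,
\begin{equation}
\label{E:size}
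\text{the entries of $\rho(w)$ lie in } \cQ_{A\ell} \cup \{0\}, \qquad \|\rho_t(w)^{\pm 1}\| \le e^{a_t |w|}.
\end{equation}
The top Lyapunov exponent is
$$
\Lambda_i(t) = \lim_{n \to \infty} \frac{1}{n} \E \log \|\rho_{i,t}(w_n)\|.
$$
It is finite by \eqref{E:size}. Along $n = 2^k$, it is a decreasing limit of continuous subharmonic functions, so it is subharmonic on $\C^*$. The top exponent of a $j$th exterior power is the sum of the $j$ largest exponents.

\begin{theorem}
\label{T:products}
Let $X_1, X_2, \dots$ be i.i.d.\ in $\GL_d(\C)$ with $\E \log^+ \|X_1^{\pm 1}\| < \infty$ and top exponent $\Lambda$. Let $H$ be the group generated by the support of $X_1$.
\begin{enumerate}[label=(\roman*)]
\item \cite{FKe} Almost surely, $\frac{1}{n} \log \|X_1 \cdots X_n\| \to \Lambda$.
\item \cite{FKi} If $H$ is irreducible, then for each nonzero row vector $v$, almost surely $\frac{1}{n} \log \|v X_1 \cdots X_n\| \to \Lambda$.
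\item \cite{Fur} Suppose that $d \ge 2$ and $H \subset \GL_d(\R)$. If every finite index subgroup of $H$ is irreducible and $H$ is unbounded in $\mathrm{PGL}_d(\R)$, then $\Lambda > \frac{1}{d} \E \log |\det X_1|$.
\end{enumerate}
\end{theorem}

Part (ii) is stated over $\R$ in \cite{FKi}, where it is shown that the exceptional vectors form a proper invariant subspace. For complex matrices this subspace is closed under multiplication by $i$, which gives the version above.

\subsection{Algebraic groups}
\label{SS:groups}

We use the following standard facts in characteristic zero, see \cite{Bor}. If $\rho$ is completely reducible, as it is for an admissible family, then $G^0$ is reductive. In that case $S$ is connected, semisimple and normal in $G$, and $G^0$ is the product of $S$ and the centre of $G^0$. The group $S$ has no nontrivial characters, and its representations are completely reducible. The commutator subgroup of a Zariski dense subgroup of $G^0$ is Zariski dense in $S$.

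\subsection{Hecke algebra representations}
\label{SS:hecke}

The facts here can be found in \cite{Jon, Tur, GP}. For every partition $Y$ of $N$, there is a representation $\pi_Y : B_N \to \GL_{d_Y}(\Z[t, t^{-1}])$ with
\begin{equation}
\label{E:hecke}
(\pi_Y(\sigma_i) - 1)(\pi_Y(\sigma_i) + t) = 0.
\end{equation}
These representations are irreducible and pairwise non-isomorphic over $\Kb$. The one-dimensional ones are $\pi_{(N)} = 1$ and $\pi_{(1^N)}(w) = (-t)^{e(w)}$. For the hook $Y = (N-j, 1^j)$, we can take $\pi_Y = \wedge^j \beta$. In particular, $\pi_{(N-1,1)} = \beta$, and $\det \beta(w) = (-t)^{e(w)}$. Writing $\doteq$ for equality up to a factor $\pm t^k$, we have
\begin{align}
\label{E:alex}
(1 + t + \dots + t^{N-1}) \Delta_w &\doteq \sum_{j=0}^{N-1} (-1)^j \tr \wedge^j \beta(w), \\
\label{E:slM}
(1 + t + \dots + t^{M-1}) P^M_w &\doteq \sum_{Y} s_Y(1, t, \dots, t^{M-1}) \tr \pi_Y(w).
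\end{align}
Here $s_Y$ is the Schur polynomial. The coefficient in \eqref{E:slM} is nonzero exactly when $Y$ has at most $M$ rows.

\section{A deterministic convergence statement}
\label{S:det}

The following criterion reduces everything to pointwise convergence. Integrality of the coefficients keeps the zeros from escaping to $0$ or $\infty$.

\begin{prop}
\label{P:det}
Let $B \ge 1$, and let $F_n \in \cQ_{Bn} \cup \{0\}$ for all large $n$. Suppose that $u_n = \frac1n \log |F_n|$ converges almost everywhere to a finite subharmonic function $\chi$ on $\C^*$. Then $F_n \ne 0$ for all large $n$, the measure $\nu = \frac{1}{2\pi}\nabla^2 \chi$ is finite, and conclusions (i)--(iii) of Theorem \ref{T:general} hold for $F_n$.
\end{prop}

\begin{proof}
Convergence to a finite limit at one point shows that $F_n \ne 0$ for large $n$. We have $u_n(t) \le B + B |\log |t||$, and no subsequence tends to $-\infty$ locally uniformly. By Lemma \ref{L:compact}, every subsequence has a further subsequence converging in $L^1_{\mathrm{loc}}$, and the limit must be $\chi$. This proves (i).

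\medskip

The measure in (ii) is $m_n = \frac{1}{2\pi} \nabla^2 u_n$. By (i), it converges to $\nu$ against compactly supported continuous functions on $\C^*$. Let $b$ and $b'$ be the highest and lowest nonzero coefficients of $F_n$. Jensen's formula gives
$$
\log |b| + \sum_z \log^+ |z| = \log \Mah(F_n) = \log |b'| + \sum_z \log^+ |z|^{-1}.
$$
Since $|b|, |b'| \ge 1$ and $\Mah(F_n) \le e^{Bn}$, we get $\int |\log |z|| \, dm_n(z) \le 2B$. Also, $m_n(\C^*) \le 2B$. The sequence $m_n$ is therefore bounded and tight on $\C^*$, so $\nu$ is finite and (ii) holds.

\medskip

Finally, the mean of a subharmonic function over the circle $|t| = e^s$ is convex in $s$. By (i), the means of $u_n$ converge to those of $\chi$ in $L^1_{\mathrm{loc}}(ds)$, and hence pointwise by convexity. Taking $s = 0$ gives (iii).
\end{proof}

\section{A small ball estimate}
\label{S:small}

Throughout this section, $\{\rho_i\}$ is admissible and $J \ne \emptyset$. We start with the estimate for exact relations, whose proof is in the appendix. Call a $K$-linear subspace $U \subset W$ \textbf{deficient} if it does not contain $W_0$.

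\begin{prop}
\label{P:escape}
There are constants $C, c > 0$ such that for every deficient subspace $U$ and every $m \ge 1$,
$$
\p(\rho(w_m) \in U) \le C e^{-cm}.
$$
\end{prop}

To turn this into a small ball estimate, we restrict the parameter. Say that $t \in \C^*$ is \textbf{Diophantine} if for all large enough integers $\ell$,
$$
|Q(t)| \ge e^{-2\ell^4} \qquad \text{for every } Q \in \cQ_\ell.
$$
Any such $t$ is transcendental. The next lemma is a crude form of a classical fact from metric number theory.

\begin{lemma}
\label{L:dioph}
Almost every $t \in \C^*$ is Diophantine.
\end{lemma}

\begin{proof}
For $Q \in \cQ_\ell$, the polynomial $t^\ell Q(t)$ has degree $D \le 2\ell$, and its leading coefficient has modulus at least $1$. The set where $|t^\ell Q(t)| \le e^{-\ell^4}$ is empty if $D = 0$. Otherwise, by Lemma \ref{L:cartan}, its area is at most
$$
c_0 e^{-2\ell^4/D} \le c_0 e^{-\ell^3}.
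$$
The set $\cQ_\ell$ has at most $(3e^\ell)^{2\ell+1}$ elements, so the sum of these areas over all $\ell$ and all $Q \in \cQ_\ell$ is finite. By the Borel--Cantelli lemma, for almost every $t$ and all large $\ell$, every $Q \in \cQ_\ell$ satisfies $|Q(t)| \ge |t|^{-\ell} e^{-\ell^4} \ge e^{-2\ell^4}$.
\end{proof}

For a linear functional $\varphi$ on $W_\C$, let $\|\varphi\|_0$ be the maximum of $|\varphi(E)|$ over the matrix units $E$ in the blocks $i \in J$.

\begin{prop}
\label{P:small}
Let $t$ be Diophantine, and let $C, c$ be as in Proposition \ref{P:escape}. There exists $\ell_0(t)$ such that for all integers $\ell \ge \ell_0(t)$ and $m \ge 1$, and every linear functional $\varphi$ on $W_\C$,
$$
\p \Big( |w_m| \le \ell \ \text{ and } \ |\varphi(\rho_t(w_m))| < e^{-\ell^5} \|\varphi\|_0 \Big) \le C e^{-cm}.
$$
\end{prop}

\begin{proof}
We may assume that $\|\varphi\|_0 > 0$. Define
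$$
\mathcal{B} = \big\{ \gamma \in \Gamma : |\gamma| \le \ell, \ |\varphi(\rho_t(\gamma))| < e^{-\ell^5} \|\varphi\|_0 \big\},
$$
and let $U$ be the $K$-span of $\rho(\mathcal{B})$. By Proposition \ref{P:escape}, it suffices to show that $U$ is deficient once $\ell$ is large.

\medskip

Suppose that $W_0 \subset U$. Choose $\gamma_1, \dots, \gamma_s \in \mathcal{B}$ whose images form a basis of $U$, and a matrix unit $E \in W_0$ with $|\varphi(E)| = \|\varphi\|_0$. There are $s$ coordinates of $W$ on which the vectors $\rho(\gamma_j)$ have a nonzero determinant $Q$. Since $E \in U$, Cramer's rule in these coordinates gives an identity in $W$ of the form
\begin{equation}
\label{E:cramer}
Q E = \sum_{j=1}^s Q_j \rho(\gamma_j).
\end{equation}
Each of $Q, Q_1, \dots, Q_s$ is a determinant of size $s \le \dim W$, whose entries are $0$, $1$, or entries of the $\rho(\gamma_j)$. By \eqref{E:size}, they all lie in $\cQ_{A'\ell} \cup \{0\}$ for an integer $A'$ depending only on $A$ and $\dim W$.

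\medskip

Now evaluate \eqref{E:cramer} at $t$, apply $\varphi$, and divide by $\|\varphi\|_0$. Since $t$ is Diophantine and $Q \ne 0$, for large $\ell$ we obtain
$$
e^{-2(A'\ell)^4} \le |Q(t)| \le (\dim W) \, e^{A'\ell (1 + |\log |t||)} e^{-\ell^5}.
$$
This is false once $\ell$ exceeds a bound that does not depend on $\varphi$ or $m$.
\end{proof}

\section{Convergence}
\label{S:conv}

\subsection{The general theorem}

We first show that $F_{w_n}(t)$ grows at least as fast as each of its terms of dimension two or more. Since the steps may be unbounded, we try several blocks and use one that happens to be short.

\begin{prop}
\label{P:lower}
Let $\{\rho_i\}$ be admissible with $J \ne \emptyset$, let $F_w$ be as in Theorem \ref{T:general}, and let $t$ be Diophantine. Then almost surely,
$$
\liminf_{n \to \infty} \frac1n \log |F_{w_n}(t)| \ge \max_{i \in J} \Lambda_i(t).
$$
\end{prop}

\begin{proof}
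For large $n$, set $m = \lfloor \log^2 n \rfloor$ and $\ell = \lceil 2m \E|g_1| \rceil$. Divide the last $m^2$ steps of $w_n$ into $m$ consecutive blocks of length $m$, with products $k_1, \dots, k_m$. These are independent copies of $w_m$. By Markov's inequality, each satisfies $|k_j| \le \ell$ with probability at least $1/2$.

\medskip

Write $w_n = x_j k_j y_j$, where $x_j$ and $y_j$ are the products of the steps before and after the $j$th block. By cyclicity of the trace, $F_{w_n}(t) = \varphi_j(\rho_t(k_j))$, where
$$
\varphi_j(X_1, \dots, X_r) = \sum_{i=1}^r \tr \big( \rho_{i,t}(y_j) C_i(t) \rho_{i,t}(x_j) X_i \big).
$$
The functional $\varphi_j$ is independent of $k_j$, so we can apply Proposition \ref{P:small} conditionally on $\varphi_j$. A union bound over $j$ shows that outside an event of probability at most $2^{-m} + mCe^{-cm}$, there is an index $j$ with
\begin{equation}
\label{E:good-block}
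|F_{w_n}(t)| \ge e^{-\ell^5} \|\varphi_j\|_0.
\end{equation}
These error probabilities are summable in $n$. Hence almost surely, such an index exists for all large $n$.

\medskip

It remains to bound $\|\varphi_j\|_0$ from below. Let $T_n = \sum_{n - m^2 < s \le n} |g_s|$. Since $m^2 = o(n)$, the strong law of large numbers gives $T_n = o(n)$ almost surely. For $i \in J$, we have
$$
C_i(t) \rho_{i,t}(w_n) = \rho_{i,t}(y_j)^{-1} \big[ \rho_{i,t}(y_j) C_i(t) \rho_{i,t}(x_j) \big] \rho_{i,t}(k_j y_j).
$$
Every entry of the bracketed matrix has modulus at most $\|\varphi_j\|_0$, and $|y_j|, |k_j y_j| \le T_n$. Therefore \eqref{E:size} and \eqref{E:good-block} give
$$
|F_{w_n}(t)| \ge d_i^{-1} e^{-\ell^5 - 2 a_t T_n} \|C_i(t) \rho_{i,t}(w_n)\|.
$$
Here $\ell^5 = O(\log^{10} n)$. Because $t$ is transcendental, $C_i(t) \ne 0$ and $\rho_{i,t}$ is irreducible over $\C$. Applying Theorem \ref{T:products}(ii) to a nonzero row of $C_i(t)$ completes the proof.
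\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
Fix a Diophantine $t$ at which the alternative in \eqref{E:ties} holds. By Lemma \ref{L:dioph}, this covers almost every $t$. By Theorem \ref{T:products}(i), almost surely
$$
\limsup_{n \to \infty} \frac1n \log |\tr (C_i(t) \rho_{i,t}(w_n))| \le \Lambda_i(t) \qquad \text{for every } i,
$$
and when $d_i = 1$ the limit exists and equals $\Lambda_i(t)$. We claim that almost surely,
\begin{equation}
\label{E:pointwise}
\frac1n \log |F_{w_n}(t)| \to \chi(t).
\end{equation}
The upper bound is immediate. If $\chi(t)$ is attained by some $i \in J$, the lower bound is Proposition \ref{P:lower}. If not, it is attained by a single index $i$, with $d_i = 1$, and this term exceeds all the others by an exponential factor. This proves \eqref{E:pointwise}.

\medskip

By Fubini's theorem, almost surely \eqref{E:pointwise} holds for almost every $t$. Moreover, almost surely $|w_n| \le (\E|g_1| + 1) n$ for all large $n$. By \eqref{E:size}, we then have $F_{w_n} \in \cQ_{Bn} \cup \{0\}$ for a constant $B$. As $\chi$ is finite and subharmonic, Proposition \ref{P:det} applies.
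\end{proof}

\subsection{Link polynomials}

Now let $\Gamma = B_N$ with $N \ge 3$.

\begin{lemma}
\label{L:hecke}
For any nonempty set $\cY$ of partitions of $N$, the family $\{\pi_Y : Y \in \cY\}$ is admissible, and the group $G$ is connected.
\end{lemma}

\begin{proof}
By \eqref{E:hecke}, we have $\rho(\sigma_i) = I - (1+t) e_i$ for an idempotent $e_i$. Thus $\rho(\sigma_i)^k = I + ((-t)^k - 1) e_i$. Since $-t$ has infinite order, $G$ contains the connected group $\{I + (s-1) e_i : s \in \Kb^*\}$, which contains $\rho(\sigma_i)$. All the generators lie in $G^0$, so $G = G^0$.

\medskip

The representation $\rho$ is completely reducible, so $G$ is the product of $S$ and its centre. The centre acts by scalars in each $\pi_Y$, and so $\pi_Y$ is irreducible on $S$.

\medskip

Suppose that $\pi_Y$ and $\pi_{Y'}$ have dimension at least $2$ and are isomorphic on $S$. After a change of basis they agree on $S$, and then $\pi_{Y'} = \zeta \pi_Y$ for a character $\zeta$ of $B_N$. The $\sigma_i$ are conjugate, so $\zeta$ takes a common value $\zeta_0$ on them. Conjugacy and irreducibility also show that $\pi_Y(\sigma_1)$ and $\pi_{Y'}(\sigma_1)$ are not scalar, so each has both eigenvalues $1$ and $-t$. Hence $\{\zeta_0, -t\zeta_0\} = \{1, -t\}$. Since $t^2 \ne 1$, this forces $\zeta_0 = 1$, and so $Y = Y'$.
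\end{proof}

\begin{proof}[Proof of Theorems \ref{T:alex} and \ref{T:jones}]
The right hand sides of \eqref{E:alex} and \eqref{E:slM} have the form
$$
F_w = \sum_{Y \in \cY} c_Y \tr \pi_Y(w), \qquad c_Y \in \Z[t, t^{-1}] \setminus \{0\},
$$
where $\cY$ contains $(N)$ and $(N-1, 1)$. In both cases $\chi = \max_{Y \in \cY} \lambda_Y$. For the Alexander polynomial, this holds because $\max_{0 \le j \le N-1} (\lambda_1 + \dots + \lambda_j) = \sum_j \max\{\lambda_j, 0\}$. The family is admissible by Lemma \ref{L:hecke}.

\medskip

We next check \eqref{E:ties}. Let $\bar e = \E e(g_1)$. The one-dimensional representations have exponents $0$ and $\bar e \log |t|$. If $\bar e \ne 0$, these differ off the unit circle. If $\bar e = 0$, then $\lambda_1 \ge \frac{1}{N-1} \bar e \log|t| = 0$, so the maximum is attained by a representation of dimension at least $2$. Theorem \ref{T:general} therefore applies to $F_{w_n}$.

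\medskip

The link polynomial differs from $F_{w_n}$ by a monomial and by a fixed factor of Mahler measure one. So conclusions (ii) and (iii) of Theorem \ref{T:general} hold for it too. Taking total masses in (ii) gives the limit of the breadth. The convergence of the zero measures will follow once we know that $\nu \ne 0$.

\medskip

Suppose that $\nu = 0$. Then $\chi$ is harmonic on $\C^*$, and $\chi \ge \lambda_{(N)} = 0$. By Liouville's theorem applied to $\chi \circ \exp$, the function $\chi$ is constant. At $t = 1$ every $\pi_Y$ factors through the symmetric group, so $\chi(1) = 0$. Hence $\lambda_1 \le 0$ everywhere.

\medskip

Now take a transcendental $t > 0$ with $\bar e \log t \ge 0$. By Lemma \ref{L:hecke}, the Zariski closure of $\beta(B_N)$ is connected, so every finite index subgroup of $\beta_t(B_N)$ is irreducible. This group is unbounded in $\mathrm{PGL}_{N-1}(\R)$, since $\beta_t(\sigma_1)$ has eigenvalues $1$ and $-t$. Theorem \ref{T:products}(iii) gives $\lambda_1(t) > \frac{1}{N-1} \bar e \log t \ge 0$, which is a contradiction.
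\end{proof}

\section{Appendix: Proof of Proposition \ref{P:escape}}

We quote two standard lemmas.

\begin{lemma}[Tits, {\cite[Lemma 4.1]{Tits}}]
\label{L:tits}
Let $L$ be a finitely generated field, and let $\alpha \in L^*$ have infinite order. Then $L$ embeds in a local field in which $|\alpha| \ne 1$.
\end{lemma}

\begin{lemma}[Furstenberg, see {\cite[Section 3.2]{Zim}}]
\label{L:furst}
Let $k$ be a local field of characteristic zero, and let $H \subset \SL_d(k)$ be an unbounded subgroup. If $H$ preserves a Borel probability measure on the projective space of $k^d$, then a finite index subgroup of $H$ preserves a proper nonzero subspace of $k^d$.
\end{lemma}

The group $\Gamma$ acts on $W$ by left multiplication through $\rho$, and this action preserves $W_0$. Let $\mathcal{X}$ be the set of $K$-subspaces $U \subset W$ such that $U \otimes \Kb$ is not invariant under left multiplication by $S$. Since $S$ is normal in $G$, the group $\Gamma$ acts on $\mathcal{X}$. A \textbf{mean} on $\mathcal{X}$ is a finitely additive probability measure defined on all subsets.

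\begin{lemma}
\label{L:mean}
There is no $\Gamma$-invariant mean on $\mathcal{X}$.
\end{lemma}

\begin{proof}
Suppose that such a mean exists. Let $H = \rho(\Gamma) \cap S$. This group contains the commutator subgroup of $\rho(\Gamma) \cap G^0$, so it is Zariski dense in $S$. As $S$ is connected, so is every finite index subgroup of $H$.

\medskip

Decompose the exterior algebra of $W \otimes \Kb$ into irreducible $S$-modules $V_1, \dots, V_q$. These are all defined over some finite extension $L$ of $K$. Each $U \in \mathcal{X}$ has a Pl\"ucker vector $x_U$, defined up to a scalar. This vector is not fixed by $S$, so it has a nonzero component in some nontrivial $V_a$. Thus $\mathcal{X}$ is covered by the finitely many $H$-invariant sets
$$
\mathcal{X}_a = \{U \in \mathcal{X} : x_U \text{ has a nonzero component in } V_a\}, \qquad V_a \text{ nontrivial}.
$$
Fix $a$ for which $\mathcal{X}_a$ has positive mean, and write $V = V_a$. The group $S$ acts on $V$ with determinant one.

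\medskip

We claim that some element of $H$ has an eigenvalue on $V$ of infinite order. Only finitely many roots of unity have degree at most $\dim V$ over the finitely generated field $L$. If the claim failed, the character of $V$ would therefore take finitely many values on $H$. By density and connectedness it would be constant on $S$, which is impossible for a nontrivial irreducible module.

\medskip

Enlarge $L$ to contain this eigenvalue, and use Lemma \ref{L:tits} to embed $L$ in a local field $k$ where the eigenvalue has absolute value different from $1$. Then $H$ has unbounded image in $\SL(V(k))$. Taking the $V$-component of $x_U$ gives an $H$-equivariant map from $\mathcal{X}_a$ to the compact projective space of $V(k)$. Integrating against the mean and normalizing gives an $H$-invariant positive functional on the continuous functions on this space, and hence an $H$-invariant probability measure. But every finite index subgroup of $H$ is dense in $S$, and so is absolutely irreducible on $V$. This contradicts Lemma \ref{L:furst}.
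\end{proof}

\begin{lemma}
\label{L:gap}
There are $C_1, c_1 > 0$ such that $\p(w_m U = U') \le C_1 e^{-c_1 m}$ for all $U, U' \in \mathcal{X}$ and all $m \ge 1$.
\end{lemma}

\begin{proof}
Let $T_g$ be the unitary operator on $\ell^2(\mathcal{X})$ with $T_g \delta_U = \delta_{gU}$, and set $T = \sum_g \mu(g) T_g$. Then $\p(w_m U = U') = \langle T^m \delta_U, \delta_{U'} \rangle \le \|T^m\|$. It suffices to show that the spectral radius of $T$ is less than $1$.

\medskip

If it is not, then since $\|T\| \le 1$, the boundary of the spectrum contains a point $\zeta$ with $|\zeta| = 1$. Boundary points of the spectrum are approximate eigenvalues, so there are unit vectors $f_j$ with $\|T f_j - \zeta f_j\| \to 0$. Then
$$
\sum_g \mu(g) \|T_g f_j - \zeta f_j\|^2 = 2 - 2 \operatorname{Re} \langle T f_j, \zeta f_j \rangle \to 0.
$$
Hence the probability vectors $|f_j|^2$ are asymptotically invariant in $\ell^1$ under each $g$ in the support of $\mu$. Any weak-$*$ cluster point is a mean invariant under this support, and so under $\Gamma$. This contradicts Lemma \ref{L:mean}.
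\end{proof}

\begin{proof}[Proof of Proposition \ref{P:escape}]
First, suppose that $U$ is deficient and $U \notin \mathcal{X}$. We show that $U$ contains no element $\rho(\gamma)$. The $\rho_i$ with $i \in J$, together with the trivial representation, are pairwise non-isomorphic irreducible representations of $S$. Also, $S$ acts trivially in the blocks $i \notin J$. By the Jacobson density theorem, the linear span of $S$ in $W \otimes \Kb$ contains $W_0$. If $\rho(\gamma) \in U$, then $S$-invariance would give $W_0 = W_0 \rho(\gamma) \subset U$, contrary to deficiency.

\medskip

Let $p_s(m)$ be the supremum of $\p(\rho(w_m) \in U)$ over deficient subspaces of dimension at most $s$. Clearly $p_0(m) = 0$. Let $s \ge 1$, and let $U \in \mathcal{X}$ be deficient of dimension at most $s$. Let $x, x', y$ be independent, with $x, x'$ distributed as $w_{m'}$ and $y$ distributed as $w_m$. By the Cauchy--Schwarz inequality,
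$$
\p(\rho(w_{m' + m}) \in U)^2 = \Big( \E \, \p\big(\rho(y) \in x^{-1} U \mid y\big) \Big)^2 \le \p\big(\rho(y) \in x^{-1} U \cap x'^{-1} U\big).
$$
By Lemma \ref{L:gap}, the subspaces $x^{-1}U$ and $x'^{-1}U$ coincide with probability at most $C_1 e^{-c_1 m'}$. When they differ, their intersection is deficient and has dimension at most $s - 1$. Together with the first paragraph, this gives
$$
p_s(m' + m)^2 \le C_1 e^{-c_1 m'} + p_{s-1}(m).
$$
Taking $m' \in \{m, m+1\}$, we see that if $p_{s-1}$ decays exponentially, then so does $p_s$. The proposition follows by induction on $s \le \dim W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aoun} R. Aoun, Transience of algebraic varieties in linear groups -- applications to generic Zariski density, \emph{Ann. Inst. Fourier} 63 (2013).

\bibitem{AS} R. Aoun and C. Sert, Law of large numbers for the spectral radius of random matrix products, \emph{Amer. J. Math.} 143 (2021).

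\bibitem{Bor} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem{BG} J. Bourgain and A. Gamburd, On the spectral gap for finitely-generated subgroups of $SU(2)$, \emph{Invent. Math.} 171 (2008).

\bibitem{Bre} E. Breuillard, A non-concentration estimate for random matrix products, unpublished note.

\bibitem{Dau} D. Dauvergne, A necessary and sufficient condition for convergence of the zeros of random polynomials, arXiv preprint, 2019.

\bibitem{Deh} P. Dehornoy, On the zeroes of the Alexander polynomial of a Lorenz knot, \emph{Ann. Inst. Fourier} 65 (2015).

\bibitem{DD} B. Deroin and R. Dujardin, Random walks, Kleinian groups, and bifurcation currents, \emph{Invent. Math.} 190 (2012).

\bibitem{DT} N. M. Dunfield and G. Tiozzo, Roots of Alexander polynomials of random positive 3-braids, arXiv preprint, 2024.

\bibitem{Fur} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963).

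\bibitem{FKe} H. Furstenberg and H. Kesten, Products of random matrices, \emph{Ann. Math. Statist.} 31 (1960).

\bibitem{FKi} H. Furstenberg and Y. Kifer, Random matrix products and measures on projective spaces, \emph{Israel J. Math.} 46 (1983).

\bibitem{GP} M. Geck and G. Pfeiffer, \emph{Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras}, Oxford University Press, 2000.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{Jon} V. F. R. Jones, Hecke algebra representations of braid groups and link polynomials, \emph{Ann. of Math.} 126 (1987).

\bibitem{KR} V. Kaloshin and I. Rodnianski, Diophantine properties of elements of $SO(3)$, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{Lev} B. Ya. Levin, \emph{Lectures on Entire Functions}, American Mathematical Society, 1996.

\bibitem{Tits} J. Tits, Free subgroups in linear groups, \emph{J. Algebra} 20 (1972).

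\bibitem{Tur} V. G. Turaev, The Yang--Baxter equation and invariants of links, \emph{Invent. Math.} 92 (1988).

\bibitem{Zim} R. J. Zimmer, \emph{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
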